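\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\title{On the number of graphs with a forbidden minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Norine, Seymour, Thomas, and Wollan showed that there are at most $c(t)^n n!$ graphs on $n$ labelled vertices with no $K_t$-minor. We prove that the least such constant satisfies $\ln c(t)=(\beta+o(1))t\sqrt{\ln t}$, where $\beta=0.529\ldots$ is explicit. We obtain a corresponding formula when $K_t$ is replaced by a $2$-connected graph on $t$ vertices, and we find the typical number of edges of these graphs. We also prove that if $g_n$ counts the $n$-vertex graphs in any infinite proper minor-closed family, then $g_n/(ng_{n-1})$ converges. In particular, every such family has a growth constant, as conjectured by Bernardi, Noy, and Welsh.
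\end{abstract}

\section{Introduction}

By Cayley's formula, there are $n^{n-2}=\ee^{n+o(n)}n!$ trees on the vertex set $[n]=\{1,\ldots,n\}$. Other sparse families grow in the same way with a different base. The base is about $9.07$ for series-parallel graphs \cite{BGKN} and about $27.2$ for planar graphs \cite{GN}.

These two families are \emph{minor-closed}: they are preserved by deleting vertices, deleting edges, and contracting edges. A minor-closed family is \emph{proper} if it omits some graph, and hence some clique $K_t$. Answering a question of Welsh, Norine, Seymour, Thomas, and Wollan \cite{NSTW} proved that at most $c(t)^n n!$ graphs on $[n]$ have no $K_t$-minor. This leaves the problem of finding how the least such $c(t)$ depends on $t$.

The corresponding problem for edges is solved. The \emph{density} of a graph is its number of edges divided by its number of vertices. Kostochka \cite{Ko} and Thomason \cite{Th84} showed that the maximum density of a graph with no $K_t$-minor has order $t\sqrt{\ln t}$, and Thomason \cite{Th} showed that it is $(\alpha+o(1))t\sqrt{\ln t}$ with $\alpha=0.319\ldots$. Counting subgraphs of the extremal graphs gives $\ln c(t)=\Omega(t\sqrt{\ln t})$. The edge bound and a separator argument, such as that of Dvo\v{r}\'ak and Norine \cite{DN}, give $\ln c(t)=O(t\ln^{3/2}t)$. We know of no earlier result that closes this gap.

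One step in \cite{NSTW} is a bound on the number of cliques in a graph with no $K_t$-minor, and Fox and Wei \cite{FW} found the correct exponent for that step. They use a peeling process, whose choices contribute only to the error term, to reach a small dense graph. In that graph the forbidden minor imposes a numerical constraint, and optimizing under this constraint gives the exponent. We use the same plan to count the graphs themselves. Let
\[
h(p)=p\ln\frac1p+(1-p)\ln\frac1{1-p},\qquad w(p)=\ln\frac1{1-p},\qquad
\beta=\max_{0<p<1}\frac{h(p)}{2\sqrt{w(p)}}.
\]
The maximum is attained at $p_0=0.196\ldots$, and $\beta=0.529\ldots$.

\begin{thm}\label{main}
The number of graphs on $[n]$ with no $K_t$-minor is at most $\ee^{(\beta+o(1))nt\sqrt{\ln t}}\,n!$. A matching lower bound holds whenever $n\ge t\ln t$.
\end{thm}

Here $o(1)$ tends to zero as $t\to\infty$, uniformly in $n$. The proof of the upper bound has three ingredients. In Subsection \ref{secsparse}, we show that graphs of density $o(t\sqrt{\ln t})$ are too few to affect the exponent. In Subsection \ref{secconn}, we show that a highly connected graph with no $K_t$-minor is small, and we count such graphs. In Subsection \ref{secsep}, we reduce to the case $n\le t^9$. A peeling process then writes any graph as the union of a sparse graph and highly connected graphs which barely overlap.

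The proof works for a general forbidden minor. For a graph $H$ on $t$ vertices, let $\mu(H)$ be the minimum of $\frac1t\sum_{u\in V(H)}x_u$ over all nonnegative weights with
\[
\sum_{uv\in E(H)}t^{-x_ux_v}\le t.
\]
This parameter was introduced by Myers and Thomason \cite{MT}, who denote it by $\gamma(H)$. Taking all weights equal to $1$ shows that $\mu(H)\le1$, and convexity gives $\mu(K_t)=1-o(1)$. So the next theorem contains Theorem \ref{main}.

\begin{thm}\label{general}
For every graph $H$ on $t$ vertices, the number of graphs on $[n]$ with no $H$-minor is at most $\ee^{(\beta\mu(H)+o(1))nt\sqrt{\ln t}}\,n!$. A matching lower bound holds whenever $H$ is $2$-connected and $n\ge t\ln t$.
\end{thm}

The constant $\beta$ is more than twice the value $\alpha\ln2$ given by the subgraphs of one extremal graph. Most graphs with no $K_t$-minor also have far fewer edges than the maximum. Let $\lambda=p_0/(2\sqrt{w(p_0)})=0.209\ldots$.

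\begin{thm}\label{edges}
Let $H$ be a $2$-connected graph on $t$ vertices and let $n\ge t\ln t$. With probability $1-o(1)$, a uniformly random graph on $[n]$ with no $H$-minor has $(\lambda\mu(H)+o(1))nt\sqrt{\ln t}$ edges.
\end{thm}

We then turn to an arbitrary proper minor-closed family $\G$. Let $\G_n$ be the set of its graphs on $[n]$, and let $g_n=|\G_n|$. If $(g_n/n!)^{1/n}$ converges, the limit is called the \emph{growth constant} of $\G$. Bernardi, Noy, and Welsh \cite{BNW} conjectured that it always exists. By the supermultiplicativity argument of McDiarmid, Steger, and Welsh \cite{MSW}, this is true when all minimal forbidden minors are $2$-connected. The family is \emph{smooth} if it has the stronger property that $g_n/(ng_{n-1})$ converges. McDiarmid \cite{Mc} proved smoothness when all minimal forbidden minors are $2$-connected, and Bender, Canfield, and Richmond \cite{BCR} proved it for graphs on a fixed surface. We show that no such hypothesis is needed.

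\begin{thm}\label{family}
Let $\G$ be a proper minor-closed family containing arbitrarily large graphs. Then $(g_n/n!)^{1/n}$ and $g_n/(ng_{n-1})$ converge to a common limit $\gamma$. If every graph in $\G$ has density at most $d$, where $d\ge1$, then $\gamma\le C^d$ for an absolute constant $C$.
\end{thm}

The existence of the first limit follows in a few lines from the reduction in Subsection \ref{secsep}, and this deduction may have been noticed before. Most of the work is in the second limit.

\medskip
\noindent{\bf Organization:} Theorems \ref{main}, \ref{general}, and \ref{edges} are proved in Section \ref{secH}, and Theorem \ref{family} is proved in Section \ref{secfamily}. The last section lists some open questions. We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$, and $N(U)$ for the set of vertices outside $U$ with a neighbor in $U$.

\section{Counting graphs with no $H$-minor}\label{secH}

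Except in Subsection \ref{secsparse}, we put $D=t\sqrt{\ln t}$. By Thomason's theorem, for large $t$ every graph of density at least $D$ has a $K_t$-minor. A graph with no $H$-minor, where $v(H)=t$, has no $K_t$-minor.

To prove Theorem \ref{edges} along the way, we give a graph $G$ the \emph{weight} $\ee^{\theta e(G)}$, where $\theta\in[-1,1]$ is fixed. Define
\[
\beta(\theta)=\sup_{0<p<1}\frac{h(p)+\theta p}{2\sqrt{w(p)}}.
\]
Both $h(p)/\sqrt{w(p)}$ and $p/\sqrt{w(p)}$ tend to zero as $p\to0$ and as $p\to1$. Hence $\beta(\theta)$ is nonnegative and bounded, and $\beta(0)=\beta$.

\subsection{On the number of sparse graphs}\label{secsparse}

Listing the edges of a graph costs about $\ln n$ per edge, which is too much for us. It is cheaper to list edges that lie together in a small dense subgraph. Such subgraphs are supplied by a theorem of Norin, Postle, and Song, who prove it with any exponent greater than $1$ in place of $2$.

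\begin{thm}[\cite{NPS}]\label{nps}
There is an absolute constant $C_0\ge1$ with the following property. Let $G$ have density $d\ge C_0$ and no minor of density at least $D$, and let $s=D/d$. Then $G$ has a subgraph with at most $C_0s^2D$ vertices and density at least $D/(C_0s^2)$.
\end{thm}

\begin{lem}\label{sparse}
Let $0<\eps\le1$ and $n\le D^9$. The number of graphs on $[n]$ with at most $\eps Dn$ edges and no minor of density at least $D$ is at most
\[
\exp\big((C_1\eps\ln(2/\eps)+o(1))Dn\big),
\]
where $C_1$ is an absolute constant and $o(1)\to0$ as $D\to\infty$.
\end{lem}

\begin{proof}
Let $A(m)$ count those of the graphs that have exactly $m$ edges. Put
\[
m_0=\frac{Dn}{\ln^2D},\qquad P(m)=\prod_{j=1}^m8C_0^2\Big(\frac{Dn}{j}\Big)^4.
\]
We show by induction that $A(m)\le n^{2m_0}P(m)$ for $m\le\eps Dn$. This is clear for $m\le m_0$, since $P(m)\ge1$.

Let $m>m_0$, so that $s=Dn/m\le\ln^2D$. By Theorem \ref{nps}, a graph counted by $A(m)$ has a subgraph $F$ with $v$ vertices and $f\ge1$ edges, where $v\le C_0s^2D$ and $v\le C_0s^2f/D$. In particular, $v^2\le C_0^2s^4f$. Given $f$, there are at most $(n+1)^{C_0s^2f/D}\le\ee^f$ choices for $V(F)$, as $D$ is large. There are then at most $(\ee v^2/(2f))^f$ choices for $E(F)$. So there are at most $(4C_0^2s^4)^f$ choices for $F$. Deleting its edges leaves a graph counted by $A(m-f)$. Every factor of $P(m)$ is at least $8C_0^2s^4$, and therefore
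\[
A(m)\le\sum_{f=1}^m(4C_0^2s^4)^f\,n^{2m_0}P(m-f)\le n^{2m_0}P(m)\sum_{f=1}^m2^{-f}.
\]
This completes the induction.

Since $(\eps Dn)^m/m!\le\ee^{\eps Dn}$, we have $P(m)\le(8C_0^2\ee^4\eps^{-4})^{\eps Dn}$. Also $n^{2m_0}\le\ee^{18Dn/\ln D}$. Summing over $m$ proves the lemma.
\end{proof}

\subsection{On the number of highly connected graphs}\label{secconn}

For a small, highly connected graph, a forbidden minor limits the number of edges in a precise way. This was proved by Thomason \cite{Th} for cliques and by Myers and Thomason \cite{MT} in general. We need only the following weak form.

\begin{thm}[\cite{Th,MT}]\label{dense}
Let $\eps>0$, let $t$ be sufficiently large, and let $H$ be a graph on $t$ vertices. Let $G$ be an $\eps N$-connected graph on $N\le D/\eps$ vertices with at least $p\binom N2$ edges, where $0<p\le1-\eps$. If $N\sqrt{w(p)}\ge(\mu(H)+\eps)D$, then $G$ has an $H$-minor.
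\end{thm}

In \cite{MT}, $\mu(H)$ is assumed to be bounded away from zero. The general case follows by adding edges to $H$. Indeed, one new edge raises $\mu(H)$ by at most $t^{-1/2}$, as is seen by adding $t^{-1/2}$ to every weight.

We also use two standard facts. Mader \cite{Ma} proved that every graph of density at least $2k$ has a $k$-connected subgraph. Thomas and Wollan \cite{TW} proved that in a $10k$-connected graph, any $k$ disjoint pairs of vertices can be joined by vertex-disjoint paths. The next proof links several small clique minors into a large one, a method used in \cite{Th} and \cite{NPS}.

\begin{lem}\label{small}
For each $0<\eps<1$ there is $C$ such that, for large $t$, every $\eps D$-connected graph with no $K_t$-minor has at most $CD$ vertices.
\end{lem}

\begin{proof}
Put $\eta=\eps^2/(256C_0)$, $k=\lceil\eta D\rceil$, $b=\lceil60/\eta^3\rceil$, and $r=\binom b2$. Suppose that $G$ is a counterexample, with $C$ large in terms of $\eps$. Implicit constants in this proof depend only on $\eps$.

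\medskip\noindent{\bf Step 1:} $G$ has $r$ disjoint $k$-connected subgraphs, each with at most $D/\eta$ vertices.

Let $X$ be the union of the vertex sets of the subgraphs found so far, so $|X|\le rD/\eta$. If $G-X$ has density at least $\eps D/8$, then by Theorem \ref{nps} it has a subgraph with at most $D/\eta$ vertices and density at least $4\eta D$. Mader's theorem then gives the next subgraph.

Otherwise, at least half of the vertices $y\notin X$ have at most $\eps D/2$ neighbors outside $X$. Each of them has a set $W_y$ of $N=\lceil\eps D/2\rceil$ neighbors in $X$. Fix $0<q<1/8$ with $\eps\sqrt{w(1-2q)}\ge4$, and consider these vertices $y$ in turn. If some $x\in W_y$ has more than $qN$ non-neighbors in $W_y$ in the current graph, contract $xy$. Each contraction adds more than $qN$ edges inside $X$, so there are $O(D)$ contractions. As $C$ is large, some $y$ is not contracted. At that moment $W_y$ induces a minor of $G$ whose complement has maximum degree at most $qN$. This minor is $N/2$-connected and has at least $(1-2q)\binom N2$ edges, and $N\sqrt{w(1-2q)}\ge2D$. By Theorem \ref{dense} it has a $K_t$-minor, a contradiction.

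\medskip\noindent{\bf Step 2:} The subgraphs can be linked by paths using $O(t)$ vertices of each.

Let $J$ be one of the subgraphs. By Menger's theorem, any two vertices of $J$ are joined by $k$ internally disjoint paths in $J$. This gives the following.
\begin{itemize}
\item[$(*)$] If $|Z|\le k/2$, then any two vertices of $J$ are joined by a path in $J$ with at most $2/\eta^2$ internal vertices, none of which is in $Z$.
\end{itemize}
Divide $[t]$ into $b$ groups of size at most $\lceil t/b\rceil$, and assign one subgraph to each pair of groups. For each $x\in[t]$, list the $b-1$ subgraphs assigned to pairs containing its group. For any two consecutive subgraphs in this list, choose a pair of \emph{terminals} of $x$, one in each subgraph. We choose all terminals to be distinct. There are fewer than $bt$ pairs and $\eps D\ge10bt$, so the pairs can be joined by disjoint paths in $G$.

Now treat the subgraphs $J$ one at a time. From each path meeting $J$, remove the part strictly between its first and last vertices in $J$. Reconnect these pairs of vertices by disjoint paths in $J$, using $(*)$ repeatedly. This uses $O(t)=o(k)$ vertices of $J$ and no new vertices elsewhere.

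\medskip\noindent{\bf Step 3:} $G$ has a $K_t$-minor.

In each $J$, the vertices not on the paths induce a graph with minimum degree at least $k/2$ and at most $D/\eta$ vertices. By averaging, some $\lfloor k/4\rfloor$ of them induce a graph of density at least $\eta^3D/20$. Since $2\lceil t/b\rceil\le\eta^3t/20$, this graph has a clique minor of order $2\lceil t/b\rceil$. Give one of its branch sets to each $x$ in the two groups assigned to $J$. Use $(*)$ to join the terminals of $x$ in $J$ to this branch set, with internal vertices not used before. This is possible because at most $k/4+O(t)\le k/2$ vertices of $J$ are ever used.

For each $x\in[t]$, the union of its branch sets and paths is connected. These unions are disjoint and pairwise adjacent, which is the required contradiction.
\end{proof}

\begin{lem}\label{cores}
Fix $0<\eps<1$, and let $v(H)=t$ and $N\ge\eps D$. The total weight of the $\eps^2D$-connected graphs on $[N]$ with no $H$-minor is at most $\ee^{(\beta(\theta)\mu(H)+o(1))DN}$.
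\end{lem}

\begin{proof}
By Lemma \ref{small}, we may assume that $N\le CD$ with $C=C(\eps)\ge1$. Fix any $0<\eta\le\eps^2/C$ with $\eps\sqrt{w(1-\eta)}\ge2$. Suppose that one of the graphs has $p\binom N2$ edges. Applying Theorem \ref{dense} with parameter $\eta$ shows first that $p<1-\eta$, and then that $N\sqrt{w(p)}<(\mu(H)+\eta)D$. The total weight of all graphs on $[N]$ with this many edges is at most $\exp\big((h(p)+\theta p)\binom N2\big)$, and
\[
(h(p)+\theta p)\binom N2\le\beta(\theta)\sqrt{w(p)}\,N^2\le\beta(\theta)(\mu(H)+\eta)DN.
\]
There are at most $N^2$ values of $p$, and $\eta$ can be arbitrarily small.
\end{proof}

\subsection{Reducing the number of vertices}\label{secsep}

Alon, Seymour, and Thomas \cite{AST} proved that the vertex set of an $n$-vertex graph with no $K_t$-minor has a partition $A,S,B$ with $|S|\le t^{3/2}\sqrt n$, with $|A|,|B|\le2n/3$, and with no edges between $A$ and $B$. Separators were used for counting in \cite{DN}. By prescribing the sizes of the two sides exactly, we obtain a sequence which is nearly subadditive in the sense of de Bruijn and Erd\H{o}s \cite{BE}.

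\begin{lem}\label{subadd}
Let $\G$ be a minor-closed family not containing $K_t$. Let $Z_n$ be the total weight of $\G_n$, with $Z_0=1$, and let $b_n=\ln(Z_n/n!)$. If $n=qm+r$ with $q\ge1$ and $0\le r<m$, then
\[
b_n\le qb_m+b_r+C_2t^3m^{-1/3}n,
\]
where $C_2$ is an absolute constant.
\end{lem}

\begin{proof}
Order the vertices of $G\in\G_n$ recursively: take a partition as above, and list $A$, then $S$, then $B$. The edges leaving any initial segment are covered by the separators along one branch of the recursion. These have total size at most $s=6t^{3/2}\sqrt n$. So for each $0\le j\le n$ there are a partition $[n]=U\cup W$ with $|U|=j$ and a set $S$ with $|S|\le s$ such that $G=G[U\cup S]\cup G[W\cup S]$.

Every graph in $\G$ has a vertex of degree at most $\Delta=O(t^{3/2})$. Deleting such a vertex shows that $Z_{i+1}\le(i+1)^{\Delta+1}\ee^\Delta Z_i$. Also $e(G[S])\le\Delta s$. Summing over $U$ and $S$, we get
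\[
Z_n\le\binom nj(n+1)^s\,\ee^{\Delta s}\big(n^{\Delta+1}\ee^\Delta\big)^sZ_jZ_{n-j}.
\]
Hence $b_n\le b_j+b_{n-j}+f(n)$, where $f(n)=Ct^3n^{2/3}$ for an absolute constant $C$.

For $q\ge2$ we have $\lfloor q/2\rfloor^{2/3}+\lceil q/2\rceil^{2/3}\ge\frac65q^{2/3}$. Induction on $q$ therefore gives $b_{qm}\le qb_m+5(q-q^{2/3})f(m)$. Finally, $b_n\le b_{qm}+b_r+f(n)$ and $f(n)\le(n/m)f(m)$.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{general}}

Like the process in \cite{FW}, the following one deletes vertices of minimum degree until a dense graph remains. It also splits along small separators, as in the proof of Mader's theorem. Fix $0<\eps<1/2$.

\medskip\noindent{\bf Peeling Process}

Begin with a list containing only the set $V(G)$, and with an edgeless graph $R$ on $V(G)$. Discard empty sets whenever they arise. While the list contains a set $U$, apply the first possible rule.
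\begin{enumerate}
\item If $G[U]$ has minimum degree less than $\eps D$, delete a vertex of minimum degree from $U$, and add its edges in $G[U]$ to $R$.
\item If $U$ has a partition $A,S,B$ with $|S|<\eps^2D$, with $A$ and $B$ nonempty, and with no edges between $A$ and $B$, replace $U$ by $A\cup S$ and $B\cup S$.
\item Remove $U$ from the list and call $G[U]$ a \emph{core}.
\end{enumerate}

The process ends, since sets are only replaced by smaller ones. The graph $G$ is the union of $R$ and the cores. Each core is $\eps^2D$-connected and has more than $\eps D$ vertices.

\begin{lem}\label{peel}
If $v(G)=n$ and the cores are $Q_1,Q_2,\ldots$, then
\[
\sum_iv(Q_i)\le\frac n{1-\eps},\qquad e(R)\le2\eps Dn,\qquad\Big|e(G)-\sum_ie(Q_i)\Big|\le2\eps Dn.
\]
\end{lem}

\begin{proof}
Let $\sigma$ be the number of splits, and let $T$ be the number of deletions plus $\sum_iv(Q_i)$. Then $T\le n+\sigma\eps^2D$. A set created by a split has more than $\eps D$ vertices, because the first rule did not apply. If $\sigma\ge1$, exactly $\sigma+1$ of these sets are never split again, and each contributes its size to $T$. Thus $\sigma\eps D\le T$, and so $T\le n/(1-\eps)\le2n$.

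It follows that $e(R)\le\eps DT\le2\eps Dn$. Every edge of $G$ outside $R$ lies in a core, and the splits create at most $\sigma(\eps^2D)^2\le2\eps Dn$ extra copies of edges. This gives the last inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\G$ be the family of graphs with no $H$-minor, and write $\mu=\mu(H)$. We first prove that for all $n$,
\begin{equation}\label{upper}
Z_n\le\ee^{(\beta(\theta)\mu+o(1))Dn}\,n!.
\end{equation}
Suppose that $n\le t^9$. A graph in $\G_n$ is determined by $R$, the list of vertex sets of the cores, and the graphs on these sets. The graph $R$ has no $K_t$-minor, so Lemma \ref{sparse} applies to it with $2\eps$ in place of $\eps$. The vertex sets have total size at most $2n$, so there are at most $(2n+1)^{2n}=\ee^{o(Dn)}$ possible lists. Lemmas \ref{cores} and \ref{peel} now give
\[
\frac{\ln Z_n}{Dn}\le2C_1\eps\ln\frac1\eps+2\eps+\frac{\beta(\theta)\mu}{1-\eps}+o(1).
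\]
As $\eps$ is arbitrary, (\ref{upper}) holds for $n\le t^9$. Lemma \ref{subadd} with $m=t^9$ extends it to all $n$. The case $\theta=0$ is the upper bound in the theorem.

For the lower bound, let $H$ be $2$-connected, let $n\ge t\ln t$, and fix $\eps>0$. We show that $g_n\ge\ee^{(\beta(\mu-3\eps)-o(1))Dn}n!$. If $\mu\le3\eps$, the $n!/2$ paths suffice. Otherwise let
\[
N=\big\lfloor(\mu-2\eps)D/\sqrt{w(p_0)}\big\rfloor.
\]
We recall from \cite{MT} why the random graph $G(N,p_0)$ almost surely has no $H$-minor. Given disjoint vertex sets $W_u$ for $u\in V(H)$, put $x_u=|W_u|\sqrt{w(p_0)/\ln t}$. The weights $x_u+\eps$ have average less than $\mu$, so
\[
\sum_{uv\in E(H)}(1-p_0)^{|W_u||W_v|}=\sum_{uv\in E(H)}t^{-x_ux_v}\ge t^{\eps^2}\sum_{uv\in E(H)}t^{-(x_u+\eps)(x_v+\eps)}>t^{1+\eps^2}.
\]
These sets are therefore the branch sets of an $H$-minor with probability at most $\exp(-t^{1+\eps^2})$. There are only $(t+1)^N=\exp(t^{1+o(1)})$ choices for them.

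The random graph is also almost surely connected with $(p_0+o(1))\binom N2$ edges. Each graph with this many edges has probability $\ee^{-(h(p_0)+o(1))N^2/2}$. So the number $M$ of connected graphs in $\G_N$ is at least $\ee^{(\beta(\mu-2\eps)-o(1))DN}$.

Choose an ordering of $[n]$. Cut it into $\lfloor n/N\rfloor$ intervals of length $N$, followed by intervals of length $1$. Place a connected graph from $\G$ on each interval, and join the first vertices of consecutive intervals. The new edges are bridges and $H$ is $2$-connected, so the resulting graph is in $\G$. Its maximum degree is at most $N+1$. Given this graph, there are at most $n(N+1)^n$ choices for the directed path of first vertices. This path determines the intervals as sets, and they can be ordered internally in at most $N^n$ ways. Thus
\[
g_n\ge\frac{M^{\lfloor n/N\rfloor}\,n!}{n(N+1)^{2n}}.
\]
Since $N=O(D)=o(n)$, this is the required bound.
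\end{proof}

\subsection{Proof of Theorem \ref{edges}}

\begin{proof}
Write $w=w(p)$ and $u=\ln(1/p)$. The derivative of $h(p)/\sqrt{w(p)}$ has the same sign as
\[
2-\frac{2w}u-\frac{\ee^w-1}w-\frac1u,
\]
which is strictly decreasing in $p$. So $p_0$ is the unique maximizer. By compactness, the maximizers in the definition of $\beta(\theta)$ tend to $p_0$ as $\theta\to0$. Hence $\beta(\theta)=\beta+\lambda\theta+o(|\theta|)$.

Given $\eps>0$, fix $0<\theta\le1$ with $\beta(\pm\theta)\le\beta\pm\lambda\theta+\eps\theta/2$. Let $G$ be the random graph in the theorem. By Markov's inequality, (\ref{upper}), and the lower bound on $g_n$,
\[
\Pr\big[e(G)\ge(\lambda\mu(H)+\eps)Dn\big]\le\frac{Z_n}{g_n}\,\ee^{-\theta(\lambda\mu(H)+\eps)Dn}\le\ee^{-(\eps\theta/2-o(1))Dn}.
\]
The same argument with $-\theta$ bounds the lower tail.
\end{proof}

\section{Counting graphs in a minor-closed family}\label{secfamily}

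Let $\G$ be as in Theorem \ref{family}. Let $d$ be a positive integer bounding the density of its graphs, and put $a_n=g_n/n!$. Every edgeless graph is in $\G$, so $a_n>0$. Also $K_t\notin\G$ for $t=2d+2$. Lemma \ref{subadd} with $\theta=0$ gives, for every $m$,
\[
\limsup_{n\to\infty}\frac{\ln a_n}n\le\frac{\ln a_m}m+C_2t^3m^{-1/3}.
\]
Taking the lower limit in $m$ shows that $\gamma=\lim a_n^{1/n}$ exists. Now take $m=D^9$, where $D$ is a large absolute constant multiple of $d$. Lemma \ref{sparse} with $\eps=1$ bounds the right side by $O(d)$, so $\gamma\le C^d$.

It remains to prove that $a_{n+1}/a_n\to\gamma$. After a preliminary lemma, we treat the cases $\gamma>0$ and $\gamma=0$ separately. From now on, constants may depend on $\G$, and asymptotic notation refers to $n\to\infty$.

\subsection{Twin components}

Two components $C,C'$ of $G-S$ are \emph{twins} if $N(C)=N(C')$ and some isomorphism from $G[C\cup N(C)]$ to $G[C'\cup N(C')]$ fixes each vertex of $N(C)$. The next lemma is a standard consequence of counting cliques; see \cite{NSTW,Ga} for similar statements.

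\begin{lem}\label{twins}
For each $s$ there is a constant $K_s^*$ such that the following holds for $G\in\G$ and $S\subseteq V(G)$. After at most $d|S|$ components of $G-S$ are discarded, each remaining component has at most $2d+1$ neighbors. Moreover, the components of $G-S$ with at most $s$ vertices form at most $K_s^*(|S|+1)$ classes of twins.
\end{lem}

\begin{proof}
Start with $G[S]$ and consider the components $C$ in turn. If two vertices of $N(C)$ are not yet adjacent, join them and discard $C$. The final graph on $S$ is a minor of $G$, so at most $d|S|$ components are discarded. The neighborhood of every other component is a clique in this minor. By repeatedly deleting a vertex of degree at most $2d$, we see that the minor has at most $4^d|S|+1$ cliques, each with at most $2d+1$ vertices. Each clique is the neighborhood of boundedly many classes of components with at most $s$ vertices.
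\end{proof}

\subsection{Families with positive growth constant}

Suppose that $\gamma>0$. We adapt Kesten's proof \cite{Ke} of the ratio limit theorem for self-avoiding walks. It requires a way to insert a vertex that never leaves $\G$, and that can be reversed in linearly many places in almost every graph.

By the theorem of Robertson and Seymour \cite{RS}, $\G$ has finitely many minimal forbidden minors. Let $L\ge3$ be at least the number of vertices of each of them. Call a path \emph{bare} if all its vertices have degree two in the graph. A \emph{slot} is either a vertex adjacent to at least $L$ leaves, or the middle edge of a bare path with $2L$ vertices. For a slot $\sigma$ of $G$, let $G+\sigma$ be obtained by attaching a new leaf to $\sigma$ in the first case, and by subdividing $\sigma$ in the second.

A vertex is \emph{removable} if it is a leaf whose neighbor is adjacent to at least $L$ other leaves, or the middle vertex of a bare path with $2L+1$ vertices. These are exactly the vertices that can arise as the new vertex of a graph $G+\sigma$. Let $X(G)$ be the number of slots and $Y(G)$ the number of removable vertices. We have $X(G)\le2v(G)$. Adding or deleting an edge or an isolated vertex changes $X$ and $Y$ by $O(L)$.

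\begin{lem}\label{slot}
If $G\in\G$ and $\sigma$ is a slot of $G$, then $G+\sigma\in\G$.
\end{lem}

\begin{proof}
Suppose that $G+\sigma$ contains a minimal forbidden minor $F$, and fix its branch sets. There are at most $L$ of them. If $\sigma$ is a vertex, then it is adjacent to at least $L+1$ leaves of $G+\sigma$, and one of these is not a branch set by itself. Deleting that leaf preserves the minor and gives a copy of $G$.

If $\sigma$ is an edge, consider the resulting bare path with $2L+1$ vertices. One of its $2L-1$ internal vertices is not a branch set by itself. That vertex is either unused or in the same branch set as one of its neighbors. Contracting a suitable edge at it preserves the minor and gives a copy of $G$. In both cases $F$ is a minor of $G$, a contradiction.
\end{proof}

Since $\G$ is arbitrary, we cannot create removable vertices by attaching new pieces, as is done in \cite{MSW}. We create them by deletion instead. Put $K=(4L+2)L^{2L+2}$.

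\begin{lem}\label{prune}
Let $C$ be a connected set of vertices in a graph, with $|C|\ge K(|N(C)|+1)$. We can delete vertices of $C$ and edges meeting $C$ so that what remains of $C$ is connected, has neighborhood $N(C)$, and contains a removable vertex. The leaves or the bare path that make this vertex removable lie in $C$.
\end{lem}

\begin{proof}
Of the edges meeting $C$, keep only a spanning tree $T$ of $C$ and one edge from each vertex of $N(C)$. Mark the ends in $C$ of the latter edges, or mark any one vertex if $N(C)$ is empty. Let $k\le|N(C)|+1$ be the number of marked vertices. Let $T_0$ be the smallest subtree containing them, and root $T$ at a vertex of $T_0$. We are done in each of the following cases.

\noindent{\bf Case 1:} $T_0$ contains a path of $2L+1$ unmarked vertices, each of degree two in $T_0$. Keep only $T_0$.

\noindent{\bf Case 2:} Some vertex has distance $2L+2$ from $T_0$ in $T$. Keep $T_0$ and the path to this vertex.

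\noindent{\bf Case 3:} Some vertex has $L+1$ children outside $T_0$. Keep $T_0$, the path to this vertex, and these children.

Suppose that none of the cases holds. At most $2k$ vertices of $T_0$ are marked or have degree at least three in $T_0$, and the other vertices of $T_0$ form fewer than $2k$ paths. So $v(T_0)\le2k(2L+1)$. Then $|C|\le v(T_0)(1+L+\cdots+L^{2L+1})<Kk$, a contradiction.
\end{proof}

\begin{lem}\label{pattern}
There is $\delta>0$ such that the proportion of graphs $G\in\G_n$ with $Y(G)<\delta n$ is $\ee^{-\Omega(n)}$.
\end{lem}

\begin{proof}
Put $s=4K(2d+1)$, and let $0<\xi\le1/s$ be a small constant. By repeated use of the separator theorem, as in \cite{LT}, there is $r=r(\xi)$ such that each $G\in\G_n$ has a set $S$ of at most $\xi n$ vertices for which every component of $G-S$ has at most $r$ vertices. Fix such a set for each $G$. Call a component \emph{small} if it has at most $s$ vertices, and \emph{large} otherwise.

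First consider graphs with at least $n/4$ vertices in small components. Such a graph has $M\ge n/(4s)$ small components. By Lemma \ref{twins}, they form $J\le2K_s^*\xi n$ classes of twins, say of sizes $m_1,\ldots,m_J$. Twins can be permuted freely, so the graph has at least $\prod_im_i!\ge(M/(\ee J))^M$ automorphisms. Amini, Fomin, and Saurabh \cite{AFS} showed that a proper minor-closed family has at most $A^n$ unlabelled graphs on $n$ vertices, for some constant $A$. We choose $\xi$ so small that $(M/(\ee J))^M\ge(2A/\gamma)^n$. Then there are at most $(\gamma/2)^nn!=\ee^{-\Omega(n)}g_n$ labelled graphs of this kind.

In every other graph, at least $n/2$ vertices lie in large components. There are at most $n/s$ large components $C$, and contracting them shows that $\sum_C|N(C)|\le2dn/s$. Call a large component \emph{good} if $|C|\ge K(|N(C)|+1)$. The other large components contain at most $K(2d+1)n/s=n/4$ vertices. So there are at least $n/(4r)$ good components.

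Let $\mathcal B$ be the set of graphs of this second kind with $Y(G)<\delta n$, and put $\ell=\lceil\delta n\rceil$. We count pairs consisting of a graph $G\in\mathcal B$ and a set of $\ell$ good components. For small $\delta$, there are at least $|\mathcal B|(n/(4r\ell))^\ell$ such pairs.

Apply Lemma \ref{prune} to each chosen component. The components are pairwise nonadjacent, so these operations do not interfere with one another. We obtain a graph $G^*\in\G$ on $n-j$ elements of $[n]$, where $j\le r\ell$. In the rest of the proof, implicit constants may depend on $r$ but not on $\delta$. A good component has at most $r$ neighbors, so $O(\ell)$ edges were deleted. Hence $Y(G^*)=O(\ell)$.

We recover the pair from $G^*$ as follows. First choose one removable vertex in each pruned component, in at most $2^{Y(G^*)}$ ways. Each pruned component is a connected set of at most $r$ vertices, all of degree at most $2r$, so there are $O(1)$ choices for it once one of its vertices is known. Its neighborhood is that of the original component. Next distribute the $j$ missing labels among the components, in at most $j!(r+1)^\ell$ ways. Finally choose the edges meeting each original component, in $O(1)$ ways per component. The number of pairs is therefore at most
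\[
\sum_{j\le r\ell}\binom njg_{n-j}\,j!\,\ee^{O(\ell)}=\ee^{O(\ell)}\,n!\sum_{j\le r\ell}a_{n-j}\le B^\ell\ee^{o(n)}g_n,
\]
where $B$ does not depend on $\delta$. The last step uses $a_m=\gamma^m\ee^{o(m)}$. Choose $\delta$ so small that $n/(4r\ell)\ge2B$ for large $n$. Then $|\mathcal B|\le2^{-\delta n+o(n)}g_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family} when $\gamma>0$]
Put $\varphi_n=a_{n+1}/a_n$, and let $\E_n$ denote the average over $\G_n$. Count the graphs in $\G_{n+1}$ with a distinguished removable vertex. By Lemma \ref{slot}, every graph invariant $f$ satisfies
\begin{equation}\label{switch}
\varphi_n\,\E_{n+1}[Yf]=\E_n\Big[\sum_{\sigma}f(G+\sigma)\Big],
\end{equation}
where $\sigma$ runs over the slots of $G$.

Let $Y'(G)=\max(Y(G),\delta v(G))$ and $\rho=X/Y'$. The invariant $\rho$ is bounded. For $G\in\G_n$ we have $Y'(G+\sigma)=(1+O(1/n))Y'(G)$ and $\rho(G+\sigma)=\rho(G)+O(1/n)$. By Lemma \ref{pattern}, $Y=Y'$ for all but an exponentially small proportion of graphs. Taking $f=1/Y'$ in (\ref{switch}) now gives
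\[
\varphi_n=\E_n[\rho]+O(1/n).
\]
Taking $f=\rho/Y'$ gives $\varphi_n\E_{n+1}[\rho]=\E_n[\rho^2]+O(1/n)$. By the Cauchy--Schwarz inequality, $\varphi_n\varphi_{n+1}\ge\varphi_n^2-O(1/n)$. So $\psi_n=\max(\varphi_n,\gamma/2)$ satisfies
\[
\psi_{n+1}\ge\psi_n-O(1/n).
\]

Let $0<\eps<\gamma/2$, and let $c>0$ be small in terms of $\eps$. If $\varphi_n\ge\gamma+\eps$, then $\varphi_j\ge\gamma+\eps/2$ for $n\le j\le(1+c)n$. If $\varphi_n\le\gamma-\eps$, then $\varphi_j\le\gamma-\eps/2$ for $(1-c)n\le j\le n$. But the product of $\varphi_j$ over either range telescopes to $\gamma^{cn}\ee^{o(n)}$. Both cases are thus impossible for large $n$, and $\varphi_n\to\gamma$.
\end{proof}

\subsection{Families with growth constant zero}

When $\gamma=0$, we must show that $g_n=o(ng_{n-1})$. We will find large classes of twins in every graph, and use them to delete a vertex in a way that is rarely reversible.

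A \emph{pattern} of length $\ell\ge1$ is a graph $F$ whose vertices are an ordered independent set of at most $2d+1$ \emph{roots}, together with $v_1,\ldots,v_\ell$. We require that no root is isolated and that $\{v_1,\ldots,v_j\}$ is connected for each $j$. A \emph{site} $\tau$ of $G$ is a pattern together with an injection of its roots into $V(G)$. For $0\le j\le\ell$, a \emph{$j$-copy} at $\tau$ is an injective extension $v_1\mapsto y_1,\ldots,v_j\mapsto y_j$ such that the edges of $G$ meeting $\{y_1,\ldots,y_j\}$ are exactly the images of the edges of $F-\{v_{j+1},\ldots,v_\ell\}$. Let $x_j(G,\tau)$ be the number of $j$-copies. Thus $x_0(G,\tau)=1$. We write $x(G,\tau)$ for $x_\ell(G,\tau)$.

Call an $n$-vertex graph \emph{$(s,M)$-rich} if the sum of $x(G,\tau)$, over the sites of length at most $s$ with $x(G,\tau)\ge M$, is at least $n/(8s)$.

\begin{lem}\label{rich}
For all $s$ and $\eps>0$ there is $M$ such that at most $\eps ng_{n-1}$ graphs in $\G_n$ are $(s,M)$-rich.
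\end{lem}

\begin{proof}
We consider only sites of length at most $s$. The vertices $y_1,\ldots,y_j$ of a copy form a connected set and have degree at most $s+2d$. So there is a constant $B=B(s)\ge1$ with the following properties.
\begin{itemize}
\item[(i)] For every $G$ we have $\sum_\tau x(G,\tau)\le Bv(G)$. Indeed, given the pattern and $y_1$, there are boundedly many choices for the rest of an $\ell$-copy and for its roots.
\item[(ii)] Deleting a vertex $y$ of degree at most $s+2d$ that is not a root of $\tau$ changes $x_j(G,\tau)$ by at most $B$. Indeed, a copy that is created or destroyed contains $y$ or a neighbor of $y$ among $y_1,\ldots,y_j$.
\end{itemize}
We may assume that $\eps<1$. Put $\eta=\eps/(16s^2B)$ and $M=3B\eta^{-s}$.

Let $G\in\G_n$ be rich, and let $\tau$ be a site of length $\ell$ with $x(G,\tau)\ge M$. Let $j$ be the least index with $x_j(G,\tau)\ge\eta^{\ell-j}x(G,\tau)$. Then $1\le j\le\ell$. For each $j$-copy $(y_1,\ldots,y_j)$ at $\tau$, let $G$ send a charge of $\eta^{j-\ell}$ to the graph $G-y_j$. In total, each rich graph sends a charge of at least $n/(8s)$.

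There are at most $ng_{n-1}$ possible recipients $G'$. Fix $G'$, $\tau$, and $j$ for which some graph $G$ sends a charge. The sender and its $j$-copy are determined by the $(j-1)$-copy $(y_1,\ldots,y_{j-1})$ in $G'$. By (ii) and the choices of $j$ and $M$, the number of these copies is
\[
x_{j-1}(G',\tau)\le\eta^{\ell-j+1}x(G,\tau)+B\le2\eta^{\ell-j+1}x(G',\tau).
\]
So $G'$ receives at most $2\eta\,x(G',\tau)$ through $\tau$ and $j$. By (i), it receives at most $2\eta sBn$ in all. Hence there are at most $16\eta s^2B\,ng_{n-1}=\eps ng_{n-1}$ rich graphs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family} when $\gamma=0$]
There are $n!/2$ paths on $[n]$, so $\G$ omits some path. Let $k$ bound the number of vertices of a path in a graph of $\G$. Fix $\eps>0$ and put $s_1=1$. For $i=1,\ldots,2k$, let $M_i$ be given by Lemma \ref{rich} for $s_i$ and $\eps$, and let $s_{i+1}$ be large in terms of $s_i$ and $M_i$. We show that for large $n$, every $G\in\G_n$ is $(s_i,M_i)$-rich for some $i\le2k$. This gives $g_n\le2k\eps ng_{n-1}$, which suffices.

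Take a depth-first search forest of $G$, and let $n_v$ be the number of vertices in the subtree rooted at $v$. Each vertex has at most $k$ ancestors, counting itself. So for some $i\le2k$, at least half of the vertices have no ancestor $v$ with $s_i<n_v\le s_{i+1}$. Let $S=\{v:n_v>s_{i+1}\}$. Since $\sum_vn_v\le kn$, we have $|S|\le kn/s_{i+1}\le n/4$.

Every edge of $G$ joins a vertex to one of its ancestors, so the components of $G-S$ are spanned by the maximal subtrees outside $S$. Hence at least $n/4$ vertices lie in components with at most $s_i$ vertices, and there are at least $n/(4s_i)$ such components. By Lemma \ref{twins}, all but at most
\[
d|S|+M_iK_{s_i}^*(|S|+1)\le\frac n{8s_i}
\]
of them have at most $2d+1$ neighbors and belong to a class of at least $M_i$ twins. Each such class defines a site $\tau$ of length at most $s_i$, and $x(G,\tau)$ is at least the size of the class. Different classes define different sites. Thus $G$ is $(s_i,M_i)$-rich.
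\end{proof}

\section{Concluding remarks}

Theorem \ref{general} determines the logarithm of the growth constant asymptotically when $H$ is $2$-connected and $\mu(H)$ is bounded away from zero. When $\mu(H)=o(1)$, the error term dominates, although Theorem \ref{family} still bounds this logarithm by a constant times the maximum density. It would be interesting to find the asymptotics for sparse graphs $H$, and to find the best constant $C$ in Theorem \ref{family} for large $d$.

We have not estimated the error term in Theorem \ref{main}. In the lower bound we joined the random pieces by single edges. They could instead overlap in many vertices, and a second-order term would have to take this into account.

Finally, our proof of Theorem \ref{family} gives no rate of convergence. Is it true that for each family with $\gamma>0$ there is $c>0$ such that $g_n/(ng_{n-1})=\gamma+O(n^{-c})$?

\begin{thebibliography}{99}
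\bibitem{AST} N. Alon, P. Seymour, and R. Thomas, A separator theorem for nonplanar graphs, \emph{J. Amer. Math. Soc.} 3 (1990).
\bibitem{AFS} O. Amini, F. V. Fomin, and S. Saurabh, Counting subgraphs via homomorphisms, \emph{SIAM J. Discrete Math.} 26 (2012).
\bibitem{BCR} E. A. Bender, E. R. Canfield, and L. B. Richmond, Coefficients of functional compositions often grow smoothly, \emph{Electron. J. Combin.} 15 (2008).
\bibitem{BNW} O. Bernardi, M. Noy, and D. Welsh, Growth constants of minor-closed classes of graphs, \emph{J. Combin. Theory Ser. B} 100 (2010); arXiv:0710.2995.
\bibitem{BGKN} M. Bodirsky, O. Gim\'enez, M. Kang, and M. Noy, Enumeration and limit laws for series-parallel graphs, \emph{European J. Combin.} 28 (2007).
\bibitem{BE} N. G. de Bruijn and P. Erd\H{o}s, Some linear and some quadratic recursion formulas II, \emph{Indag. Math.} 14 (1952).
\bibitem{DN} Z. Dvo\v{r}\'ak and S. Norine, Small graph classes and bounded expansion, \emph{J. Combin. Theory Ser. B} 100 (2010).
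\bibitem{FW} J. Fox and F. Wei, On the number of cliques in graphs with a forbidden minor, \emph{J. Combin. Theory Ser. B} 126 (2017).
\bibitem{Ga} J. Gajarsk\'y et al., Kernelization using structural parameters on sparse graph classes, \emph{J. Comput. System Sci.} 84 (2017).
\bibitem{GN} O. Gim\'enez and M. Noy, Asymptotic enumeration and limit laws of planar graphs, \emph{J. Amer. Math. Soc.} 22 (2009).
\bibitem{Ke} H. Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963).
\bibitem{Ko} A. V. Kostochka, Lower bound of the Hadwiger number of graphs by their average degree, \emph{Combinatorica} 4 (1984).
\bibitem{LT} R. J. Lipton and R. E. Tarjan, Applications of a planar separator theorem, \emph{SIAM J. Comput.} 9 (1980).
\bibitem{Ma} W. Mader, Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte, \emph{Abh. Math. Sem. Univ. Hamburg} 37 (1972).
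\bibitem{Mc} C. McDiarmid, Random graphs from a minor-closed class, \emph{Combin. Probab. Comput.} 18 (2009).
\bibitem{MSW} C. McDiarmid, A. Steger, and D. J. A. Welsh, Random planar graphs, \emph{J. Combin. Theory Ser. B} 93 (2005).
\bibitem{MT} J. S. Myers and A. Thomason, The extremal function for noncomplete minors, \emph{Combinatorica} 25 (2005).
\bibitem{NPS} S. Norin, L. Postle, and Z.-X. Song, Breaking the degeneracy barrier for coloring graphs with no $K_t$ minor, \emph{Adv. Math.} 422 (2023).
\bibitem{NSTW} S. Norine, P. Seymour, R. Thomas, and P. Wollan, Proper minor-closed families are small, \emph{J. Combin. Theory Ser. B} 96 (2006).
\bibitem{RS} N. Robertson and P. D. Seymour, Graph minors XX. Wagner's conjecture, \emph{J. Combin. Theory Ser. B} 92 (2004).
\bibitem{TW} R. Thomas and P. Wollan, An improved linear edge bound for graph linkages, \emph{European J. Combin.} 26 (2005).
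\bibitem{Th84} A. Thomason, An extremal function for contractions of graphs, \emph{Math. Proc. Cambridge Philos. Soc.} 95 (1984).
\bibitem{Th} A. Thomason, The extremal function for complete minors, \emph{J. Combin. Theory Ser. B} 81 (2001).
\end{thebibliography}

\end{document}
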